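\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Nn}{\mathbb N}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Oo}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

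\title[Boundedness of log canonical places]{Uniform boundedness of log canonical places with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a log canonical threshold is computed by a divisor whose log discrepancy is bounded in terms of the dimension, the coefficients and the value of the threshold. The bound is independent of the ambient singularity. For this we prove the Cartier divisor conjecture of Birkar and Shokurov assuming a bound on log discrepancies only over the given point.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: introduction}

All varieties below are quasi-projective over $\Cc$.

Let $(X,B)$ be a log canonical pair with $K_X$ $\Qq$-Cartier. Its log canonical thresholds and minimal log discrepancies are minima over infinitely many divisors over $X$, and one would like to know how complicated a minimizing divisor $E$ has to be. The usual measure is the log discrepancy $a(E;X)$ of $E$ with respect to the variety alone. Musta\c t\u a and Nakamura \cite{MN18} conjectured that on a fixed klt germ the minimal log discrepancy is computed by some $E$ with $a(E;X)$ bounded in terms of the coefficients. Han, Liu and Luo \cite{HL20, HLL22} asked for a bound that does not depend on the germ either (Conjecture \ref{conj: uniform}).

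The uniform conjecture is known for surfaces \cite{HL20} and for terminal threefold pairs \cite{HLL22}. Smooth threefolds are treated in \cite{Kaw23}. When the minimal log discrepancy is zero, the question is about divisors computing log canonical thresholds. On a fixed klt germ this case can be handled by generic limits (see \cite{dFEM11, Kaw18}). Generic limits need the germs to lie in a bounded family, so they do not apply to all germs of a given dimension at once.

We settle the question for log canonical thresholds in every dimension and on arbitrary log canonical pairs. Suppose that $(X,\Delta+B)$ is lc of dimension $d$, that $B$ is $\Rr$-Cartier, and that the coefficients of $\Delta$ and $B$ lie in a DCC set $I$. Then every lc center of $(X,\Delta+B)$ is the center of a divisor $E$ with
\[
a(E;X,\Delta+B)=0\quad\text{and}\quad a(E;X,\Delta)\le \ell(d,I)
\]
(Theorem \ref{thm: main}). Nothing is assumed about the Cartier index, the embedding dimension or the minimal log discrepancies of $X$.

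The proof rests on a second result. Let $X\to Z$ be a Fano type contraction, let $(X,B)$ be lc with $-(K_X+B)$ nef over $Z$, and let $z\in Z$ be a closed point. We prove that
\begin{equation}\label{eq: intro}
\mld(X/Z\ni z,B)\ge\epsilon\quad\Longrightarrow\quad \lct(\fm_z;X,B)\ge\tau(d,\epsilon)>0
\end{equation}
(Theorem \ref{thm: pointwise}). If $(X,B)$ is $\epsilon$-lc everywhere, this is the Cartier divisor conjecture of Birkar and Shokurov. That conjecture was proved over curves in \cite{Bir23}, over surfaces in \cite{Che24}, and in general in the recent preprints \cite{OAI26a, OAI26b}. The weaker hypothesis in \eqref{eq: intro} is the one under which Ambro \cite{Amb22} treats toric germs. It is also a necessary condition, and it allows lc centers to meet the fiber over $z$. We need this freedom for Theorem \ref{thm: main}.

The theorem of \cite{OAI26b} is our deepest input, and we use it as a black box. Two steps are added to it.

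(1) We remove the small log discrepancies that do not lie over $z$. On the anticanonical cone the underlying variety is canonical, so all small log discrepancies are caused by the boundary. We then truncate the equations of the boundary by a high power of $\fm_z$. The new pair is $\epsilon$-lc everywhere, and a prescribed divisor over $z$ keeps its log discrepancy.

(2) We pass from small log discrepancies to zero ones. By the uniform decomposition into rational pairs of Nakamura \cite{Nak16} and Li \cite{Li20}, there is a gap above zero in the log discrepancies near an lc center.

We give three applications. Log canonical thresholds computed at a point are finitely determined, with an order that depends only on the dimension and the threshold (Corollary \ref{cor: determinacy}). On klt germs of bounded Gorenstein index, minimal log discrepancies are computed by divisors of bounded order along the maximal ideal (Theorem \ref{thm: order}). On the same germs, the small minimal log discrepancies of one ideal with a DCC exponent satisfy the ACC (Theorem \ref{thm: small}). We do not prove Conjecture \ref{conj: uniform} for positive minimal log discrepancies in general.

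The paper is arranged as follows. Section \ref{sec: preliminaries} fixes notation and states the results that we quote. The conjectures and the two main theorems are formulated in Section \ref{sec: statements}. Step (1) is carried out in Section \ref{sec: cone} and step (2) in Section \ref{sec: places}. Section \ref{sec: applications} contains the applications.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{Notation and conventions}

A pair $(X,B)$ consists of a normal variety $X$ and an $\Rr$-divisor $B\ge0$ with $K_X+B$ $\Rr$-Cartier. The notation $B\in I$ means that the nonzero coefficients of $B$ lie in $I$. A set of real numbers is DCC (resp.\ ACC) if it contains no strictly decreasing (resp.\ increasing) infinite sequence. Finite sums of elements of a DCC set of positive numbers again form a DCC set.

A divisor over $X$ is a prime divisor $E$ on a normal birational model of $X$. We write $a(E;X,B)$ for its log discrepancy, and $a(E;X)$ when $B=0$. The pair is lc, klt or $\epsilon$-lc if all log discrepancies are $\ge0$, $>0$ or $\ge\epsilon$ respectively. An lc place of an lc pair is a divisor with log discrepancy $0$, and its center on $X$ is an lc center. For an effective $\Rr$-Cartier divisor or an ideal $D$, we write $\lct(D;X,B)$ for the log canonical threshold.

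A contraction is a projective morphism $f\colon X\to Z$ of normal varieties with $f_*\Oo_X=\Oo_Z$. It is of Fano type if $-(K_X+\Theta)$ is ample over $Z$ for some klt pair $(X,\Theta)$. Let $z\in Z$ be a closed point with ideal $\fm_z$. A divisor $E$ over $X$ \emph{lies over $z$} if $\ord_E\fm_z>0$. We put
\[
\mld(X/Z\ni z,B)=\inf\{a(E;X,B)\mid E\text{ lies over }z\},
\]
and write $\mld_z(X,B)$ when $f$ is the identity.

An $\Rr$-ideal is a formal product $\fa=\prod\fa_j^{b_j}$ of nonzero ideals with exponents $b_j>0$. If $K_X$ is $\Qq$-Cartier, we put $a(E;X,\fa)=a(E;X)-\sum b_j\ord_E\fa_j$, and use the same terminology as for pairs.

\subsection{Log smooth pairs and general members}

We record two standard facts.

\begin{lemma}\label{le: snc}
Let $\sum G_j$ be a simple normal crossing divisor on a smooth variety $W$, and let $b_j\le1$ be real numbers. If the center of a divisor $F$ over $W$ is contained in $G_k$, then $a(F;W,\sum b_jG_j)\ge1-b_k$.
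\end{lemma}

\begin{proof}
We have $a(F;W,\sum b_jG_j)=a(F;W,\sum G_j)+\sum(1-b_j)\ord_FG_j$. Every term is nonnegative, and $\ord_FG_k\ge1$.
\end{proof}

\begin{lemma}\label{le: general}
Let $X$ be affine, let $x\in X$ be a closed point, and let $(X,\fa)$ be lc, where $\fa=\prod\fa_j^{c_j}$ and $c_j\le\frac12$. Let $g_j$ be a general $\Cc$-linear combination of a finite set of generators of $\fa_j$, and put $B=\sum c_j\di(g_j)$. Then
\begin{enumerate}
\item $a(E;X,B)\le a(E;X,\fa)$ for every $E$,
\item $(X,B)$ is lc and has the same lc places as $(X,\fa)$,
\item if $(X,\fa)$ is $\epsilon$-lc with $\epsilon\le\frac12$, then so is $(X,B)$, and
\item $\mld_x(X,B)=\mld_x(X,\fa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $g_j\in\fa_j$. Take a log resolution of $X$ and $\fm_x\prod\fa_j$. On it, the crepant pullback of $B$ is that of $\fa$ plus $\sum c_jM_j$, where the $M_j$ are general members of free linear systems. By Bertini's theorem the total support has simple normal crossings, each $M_j$ is reduced, and no $M_j$ shares a component with the rest. Lemma \ref{le: snc} gives (3) and shows that $(X,B)$ is lc. It also shows that no lc place of $(X,B)$ has its center in some $M_j$, which gives (2). Finally, it shows that both sides of (4) are the least log discrepancy of a component of the preimage of $x$.
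\end{proof}

The ideals $\fa_j$ may repeat. Hence the lemma applies to any $\Rr$-ideal with exponents at most $M$, after each factor $\fa_j^{b_j}$ is split into $\lceil2M\rceil$ equal factors. If the $b_j$ lie in a DCC set, then the coefficients of $B$ lie in a DCC set depending only on that set and $M$.

\subsection{Results used in the proofs}

\begin{theorem}[{ACC for log canonical thresholds \cite[Theorem 1.1]{HMX14}}]\label{thm: ACC}
Let $d\in\Nn$, and let $I\subset(0,1]$ and $J\subset\Rr_{>0}$ be DCC sets. The numbers $\lct(D;X,\Lambda)$, where $(X,\Lambda)$ is lc of dimension $d$, $\Lambda\in I$, and $D\in J$ is $\Rr$-Cartier, form an ACC set.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{HMX14}}]\label{thm: local ACC}
For $d\in\Nn$ and a DCC set $I\subset(0,1]$ there is a finite set $I_0\subset I$ with the following property. If $(X,\Theta)$ is lc of dimension $d$, $\Theta\in I$, and some lc center is contained in every component of $\Theta$, then $\Theta\in I_0$.
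\end{theorem}

The next statement comes from \cite[Theorem 1.6]{Nak16}. We use it in the form given in \cite[Theorem 4.2]{Li20}.

\begin{theorem}[Uniform decomposition]\label{thm: decomposition}
For $d\in\Nn$ and a finite set $I_0\subset(0,1]$ there are finite sets $\Gamma\subset(0,1]$ and $J\subset(0,1]\cap\Qq$ with the following property. If $(X,\Theta)$ is a $\Qq$-factorial lc pair of dimension $d$ and $\Theta\in I_0$, then $\Theta=\sum r_i\Theta_i$, where $r_i\in\Gamma$, $\sum r_i=1$, $\Theta_i\in J$, and each $(X,\Theta_i)$ is lc.
\end{theorem}

\begin{theorem}[{Complements \cite[Theorem 1.8]{Bir19}}]\label{thm: complements}
For $d\in\Nn$ and a finite set $J\subset(0,1]\cap\Qq$ there is $n\in\Nn$ with the following property. Let $X\to Z$ be a Fano type contraction with $\dim X=d$ and $\dim Z>0$. Let $(X,\Theta)$ be lc with $\Theta\in J$ and $-(K_X+\Theta)$ nef over $Z$. Then over a neighborhood of any point of $Z$ there is $\Theta^+\ge\Theta$ such that $(X,\Theta^+)$ is lc and $n(K_X+\Theta^+)\sim0$.
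\end{theorem}

From \cite{OAI26b} we need only the case of the identity contraction.

\begin{theorem}[{\cite[Theorem 1]{OAI26b}}]\label{thm: Cartier}
For $d\in\Nn$ and $\epsilon>0$ there is $\tau_0(d,\epsilon)>0$ with the following property. Let $(X,B)$ be an $\epsilon$-lc pair of dimension $d$ with $B$ a $\Qq$-divisor, and let $x\in X$ be a closed point. Then there is a nonzero $h\in\fm_x\Oo_{X,x}$ such that $(X,B+\tau_0\di(h))$ is lc near $x$.
\end{theorem}

The last two results are used only in Section \ref{sec: applications}.

\begin{theorem}[{\cite[Theorem 1.2]{Nak16}}]\label{thm: discrete}
Fix $d,r\in\Nn$ and a finite set $I_0\subset\Rr_{>0}$. Consider the lc pairs $(X,\fa)$ of dimension $d$ with $rK_X$ Cartier and with exponents in $I_0$. Their positive log discrepancies are bounded away from zero.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{dFEM11}}]\label{thm: dFEM}
Let $\fa$ be a proper nonzero ideal on an lc variety $X$, and let $E$ compute $\lct(\fa;X)$. Put $\fq=\{h\in\Oo_X\mid\ord_Eh>\ord_E\fa\}$. If $\fb+\fq=\fa+\fq$, then $\fa$ and $\fb$ have the same log canonical threshold on a neighborhood of the center of $E$.
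\end{theorem}

\section{The boundedness conjectures}\label{sec: statements}

\subsection{Divisors computing minimal log discrepancies}

The following strengthens the conjecture of \cite{MN18}, in which the germ is fixed.

\begin{conjecture}[{\cite{HL20, HLL22}}]\label{conj: uniform}
For $d\in\Nn$ and a DCC set $I\subset(0,1]$ there is $\ell>0$ with the following property. Let $(X,B)$ be an lc pair of dimension $d$ with $K_X$ $\Qq$-Cartier and $B\in I$, and let $x\in X$ be a closed point. Then some divisor $E$ over $x$ satisfies $a(E;X,B)=\mld_x(X,B)$ and $a(E;X)\le\ell$.
\end{conjecture}

Our main result contains the case $\mld_x(X,B)=0$. It also allows an ambient boundary and centers of any dimension.

\begin{theorem}\label{thm: main}
For $d\in\Nn$ and a DCC set $I\subset(0,1]$ there is $\ell=\ell(d,I)$ with the following property. Assume that
\begin{enumerate}
\item $(X,\Delta)$ is a pair of dimension $d$ and $B\ge0$ is $\Rr$-Cartier,
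\item $\Delta\in I$ and $B\in I$, and
\item $(X,\Delta+B)$ is lc and $V$ is one of its lc centers.
\end{enumerate}
Then $(X,\Delta+B)$ has an lc place $E$ with center $V$ such that $a(E;X,\Delta)\le\ell$.
\end{theorem}

\begin{corollary}\label{cor: lct}
Fix $d\in\Nn$, $c>0$ and a DCC set $I\subset\Rr_{>0}$. Let $(X,\Delta)$ be lc of dimension $d$ with $\Delta\in I$, and let $D\in I$ be $\Rr$-Cartier with $\lct(D;X,\Delta)=c$. Then this threshold is computed by a divisor $E$ with $a(E;X,\Delta)$ bounded in terms of $d$, $c$ and $I$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm: main} to $B=cD$ and an lc center contained in $\Supp D$.
\end{proof}

\begin{remark}
The DCC assumption cannot be replaced by a lower bound on the coefficients. For odd $q\ge3$, the pair $(\Aa^2,(\frac12+\frac1q)\di(x^2+y^q))$ has exactly one lc place $E$, and $a(E;\Aa^2)=q+2$. One also cannot bound all lc places, as $(\Aa^2,\di(xy))$ shows.
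\end{remark}

\subsection{Cartier divisors through a point}

\begin{theorem}\label{thm: pointwise}
For $d\in\Nn$ and $\epsilon>0$ there is $\tau=\tau(d,\epsilon)\in(0,1]$ with the following property. Assume that
\begin{enumerate}
\item $f\colon X\to Z$ is a Fano type contraction, $\dim X=d$ and $\dim Z>0$,
\item $(X,B)$ is lc and $-(K_X+B)$ is nef over $Z$, and
\item $z\in Z$ is a closed point with $\mld(X/Z\ni z,B)\ge\epsilon$.
\end{enumerate}
Then
\begin{equation}\label{eq: pointwise}
a(E;X,B)\ge\tau\ord_E\fm_z\quad\text{for every divisor $E$ over $X$.}
\end{equation}
Moreover, after shrinking $Z$ around $z$, there is an effective Cartier divisor $D$ through $z$ such that $(X,B+\tau f^*D)$ is lc.
\end{theorem}

\begin{remark}
Inequality \eqref{eq: pointwise} implies $\mld(X/Z\ni z,B)\ge\tau$. So in a fixed dimension the threshold of $\fm_z$ is small if and only if the minimal log discrepancy over $z$ is small. The Fano type assumption is needed. A minimal elliptic surface with a smooth fiber of multiplicity $m$ over $z$ has minimal log discrepancy $1$ over $z$, while the threshold is $1/m$.
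\end{remark}

\section{Truncation on the anticanonical cone}\label{sec: cone}

Let $X\to Z$ be a Fano type contraction with $Z$ affine and $X$ $\Qq$-factorial. Fix a rational top form $\omega$ on $X$, and put $K_X=\di(\omega)$. With $t$ an indeterminate, define
\[
R=\bigoplus_{j\ge0}R_j,\qquad R_j=H^0(X,-jK_X)\,t^j\subset\Cc(X)[t],\qquad C=\Spec R.
\]
Then $R_0=\Oo(Z)$, and $R$ is finitely generated by \cite[Corollary 1.3.2]{BCHM10}. Since $-K_X$ is big over $Z$, the fraction field of $R$ is $\Cc(X)(t)$. Thus $C$ is birational to $X\times\Pp^1$ over $Z$. Every divisor over $C$ has a center on $X\times\Pp^1$, because the latter is proper over $Z$.

Suppose that $(X,B)$ is a pair with
\begin{equation}\label{eq: sections}
K_X+B=\sum_ic_i\di(\varphi_i),\qquad s_i:=\varphi_it^m\in R_m,\qquad c_i>0,\qquad\sum_ic_i=\frac1m.
\end{equation}
Write $X_0$ and $X_\infty$ for the divisors $t=0$ and $t=\infty$ on $X\times\Pp^1$, and put
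\[
\widehat B=B\times\Pp^1+X_0+X_\infty.
\]
Part (1) of the next lemma is a known property of anticanonical cones. It is also used in \cite{OAI26a} for birational contractions.

\begin{lemma}\label{le: cone}
In this setting the following hold.
\begin{enumerate}
\item $C$ is normal, $K_C\sim0$, and $a(F;C)\ge1$ for every divisor $F$ over $C$.
\item For every divisor $F$ over $C$,
\begin{equation}\label{eq: crepant}
a(F;C)-\sum_ic_i\ord_Fs_i=a(F;X\times\Pp^1,\widehat B).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For a prime divisor $P\subset X$, define a valuation of $\Cc(X)(t)$ by
\[
w_P\Big(\sum\psi_jt^j\Big)=\min_j\,(\ord_P\psi_j-j\ord_P\omega).
\]
The ring $R$ is the intersection of $\Cc(X)[t]$ with the valuation rings of the $w_P$. Hence $R$ is normal. By \cite[Theorem 12.3]{Mat86}, each prime divisor of $C$ is given by some $w_P$ or by a height one prime of $\Cc(X)[t]$.

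The form $\Omega=\omega\wedge dt$ has order zero at the height one primes of $\Cc(X)[t]$. Let $\pi$ be a uniformizer at $P$, and put $k=\ord_P\omega$ and $y=\pi^kt$. Then $w_P$ is the order along $P\times\Aa^1_y$, and $\Omega=\pi^{-k}\omega\wedge dy$ has order zero there. Therefore $\di_C(\Omega)=0$.

The left side of \eqref{eq: crepant} is now $1+\ord_F\Omega-\sum c_i\ord_Fs_i$. On $X\times\Pp^1$ we have $\di(\Omega)=K_X\times\Pp^1-2X_\infty$, and so
\[
\sum_ic_i\di(s_i)=(K_X+B)\times\Pp^1+X_0-X_\infty=\di(\Omega)+\widehat B.
\]
Hence the right side of \eqref{eq: crepant} is given by the same expression. This proves (2).

Since $X$ is of Fano type over the affine variety $Z$, there is a klt pair $(X,\Theta)$ with $K_X+\Theta=\frac1m\di(\varphi)$ for some $m$ and $\varphi$. Put $s=\varphi t^m\in R_m$. By (2),
\[
a(F;C)=a(F;X\times\Pp^1,\widehat\Theta)+\tfrac1m\ord_Fs.
\]
Both terms on the right are nonnegative. The first vanishes only for $F=X_0$ or $F=X_\infty$, and $s$ has nonzero order along both. So $a(F;C)$ is a positive integer.
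\end{proof}

Adding a high power of the maximal ideal to a given ideal is a familiar device in the study of thresholds (see \cite{dFEM11, MN18}). We apply it on $C$, with the ideal of the whole fiber over $z$.

\begin{proof}[Proof of Theorem \ref{thm: pointwise}]
We may assume that $\epsilon\le\frac12$. We show that
\[
\tau=\min\{1,\tau_0(d+1,\epsilon)\}
\]
works, where $\tau_0$ is as in Theorem \ref{thm: Cartier}. We may take $Z$ affine. The last assertion follows from \eqref{eq: pointwise}: let $D$ be the divisor of a general linear combination of generators of $\fm_z$, and apply Bertini's theorem on a log resolution. Inequality \eqref{eq: pointwise} is trivial unless $E$ lies over $z$. We fix such an $E$.

\medskip

\noindent Step 1. We reduce to the setting of \eqref{eq: sections}.

After a small $\Qq$-factorialization we may assume that $X$ is $\Qq$-factorial. By \cite[Theorem 3.9.1]{BCHM10}, $-(K_X+B)$ is semi-ample over $Z$. Shrinking $Z$, we can write $-(K_X+B)\sim_\Rr A=\sum a_jA_j$, where $0<a_j\le\frac12$ and the $A_j$ are general members of free linear systems. Apply Lemma \ref{le: snc} on a log resolution of $(X,B)$ and $\fm_z\Oo_X$. It shows that $(X,B+A)$ is lc and has the same minimal log discrepancy over $z$. Since $a(E;X,B)\ge a(E;X,B+A)$, we may replace $B$ by $B+A$.

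Now $K_X+B=\sum\lambda_j\di(\psi_j)$ for some $\lambda_j\in\Rr$ and $\psi_j\in\Cc(X)^*$. The vectors $(\mu_j)$ with $\sum\mu_j\di(\psi_j)-K_X\ge0$ form a rational polyhedron. It contains $(\lambda_j)$, which is therefore a convex combination of its rational points. Clearing denominators gives \eqref{eq: sections} for some $m\ge2$. In particular $c_i\le\frac12$.

\medskip

\noindent Step 2. For $N\in\Nn$ consider the $\Rr$-ideal
\[
\fa_N=\prod_i\big((s_i)+\fm_z^NR\big)^{c_i}
\]
on $C$. We claim that $(C,\fa_N)$ is $\epsilon$-lc for every $N$.

Let $F$ be a divisor over $C$. If $\ord_F\fm_z=0$, then $a(F;C,\fa_N)=a(F;C)\ge1$ by Lemma \ref{le: cone}(1). Suppose that $\ord_F\fm_z>0$. By \eqref{eq: crepant},
\[
a(F;C,\fa_N)\ge a(F;X\times\Pp^1,\widehat B).
\]
Let $W$ be a log resolution of $(X,B)$ and $\fm_z\Oo_X$. The crepant pullback of $\widehat B$ to $W\times\Pp^1$ has simple normal crossing support and coefficients at most $1$. The center of $F$ on $W\times\Pp^1$ is contained in $G\times\Pp^1$ for some prime divisor $G\subset W$ lying over $z$. By Lemma \ref{le: snc},
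\[
a(F;X\times\Pp^1,\widehat B)\ge a(G;X,B)\ge\epsilon.
\]
This proves the claim.

\medskip

\noindent Step 3. We lift $E$ to a divisor over the closed point $o\in C$ with ideal
\[
\fm_o=\fm_z\oplus\bigoplus_{j>0}R_j.
\]

For an integer $k$, let $F$ be the divisor defined by
\[
\ord_F\Big(\sum\psi_jt^j\Big)=\min_j\,(\ord_E\psi_j+jk).
\]
If $\pi$ is a uniformizer at $E$ and $y=\pi^{-k}t$, then $F=E\times\Aa^1_y$. Hence
\[
\ord_F(\omega\wedge dt)=\ord_E\omega+k.
\]
The algebra $R$ is generated over $R_0$ by finitely many homogeneous elements of positive degree. Choose $k$ so large that each of them has order at least $\ord_E\fm_z$ along $F$. Then $F$ is a divisor over $C$, and
\begin{equation}\label{eq: order}
\ord_F\fm_o=\ord_E\fm_z.
\end{equation}
Next choose $N$ with $N\ord_E\fm_z\ge\ord_Fs_i$ for all $i$. Then the truncation does not change the orders along $F$. Since $m\sum c_i=1$, we get
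\begin{equation}\label{eq: same}
a(F;C,\fa_N)=1+\ord_E\omega+k-\sum_ic_i(\ord_E\varphi_i+mk)=a(E;X,B).
\end{equation}

\medskip

\noindent Step 4. Choose rational numbers $0<c_i'\le c_i$, and let $\fa_N'$ be the $\Rr$-ideal with the same factors as $\fa_N$ and exponents $c_i'$. It is $\epsilon$-lc by Step 2. Lemma \ref{le: general} gives a $\Qq$-divisor $B'$ such that $(C,B')$ is $\epsilon$-lc and $a(F;C,B')\le a(F;C,\fa_N')$. Apply Theorem \ref{thm: Cartier} to $(C,B')$ at $o$, and let $h$ be the resulting function. Then
\[
a(F;C,\fa_N')\ge a(F;C,B')\ge\tau\ord_Fh\ge\tau\ord_F\fm_o.
\]
Letting $c_i'\to c_i$ and using \eqref{eq: order} and \eqref{eq: same}, we obtain \eqref{eq: pointwise}.
\end{proof}

\section{Small log discrepancies v.s.\ lc places}\label{sec: places}

Theorem \ref{thm: pointwise} can be read as a way to produce divisors of small log discrepancy with a prescribed center. The following lemma shows that near an lc center such divisors are lc places. Gaps of this kind are also obtained from complements in \cite{HLS19}.

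\begin{lemma}\label{le: gap}
For $d\in\Nn$ and a DCC set $I\subset(0,1]$ there is $\gamma>0$ with the following property. Let $Y$ be a $\Qq$-factorial klt variety of dimension $d$, and let $(Y,\Theta)$ be lc with $\Theta\in I$. Assume that a closed point $y$ is an lc center. Then every divisor $E$ whose center contains $y$ satisfies $a(E;Y,\Theta)=0$ or $a(E;Y,\Theta)\ge\gamma$.
\end{lemma}

\begin{proof}
We may shrink $Y$ around $y$, so we assume that all components of $\Theta$ contain $y$. By Theorem \ref{thm: local ACC}, $\Theta\in I_0$ for a finite set $I_0$ depending only on $d$ and $I$. Write $\Theta=\sum r_i\Theta_i$ as in Theorem \ref{thm: decomposition}, with $r_i\in\Gamma$ and $\Theta_i\in J$. Then
\begin{equation}\label{eq: convex}
a(E;Y,\Theta)=\sum_ir_i\,a(E;Y,\Theta_i)
\end{equation}
for every $E$, and all terms are nonnegative. In particular, $y$ is an lc center of each $(Y,\Theta_i)$.

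The identity of $Y$ is of Fano type. So Theorem \ref{thm: complements} gives $n=n(d,J)$ and divisors $\Theta_i^+\ge\Theta_i$ near $y$ such that $(Y,\Theta_i^+)$ is lc and $n(K_Y+\Theta_i^+)\sim0$. The effective $\Qq$-Cartier divisor $\Theta_i^+-\Theta_i$ cannot contain the lc center $y$. Hence $n(K_Y+\Theta_i)$ is Cartier near $y$, and $a(E;Y,\Theta_i)\in\frac1n\Zz$ whenever the center of $E$ contains $y$. By \eqref{eq: convex} we can take $\gamma=\frac1n\min\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We first reduce to a $\Qq$-factorial klt variety, and then cut the center down to a point.

\medskip

\noindent Step 1. The pair $(X,\Delta)$ is lc. Let $g\colon(Y,\Delta_Y)\to(X,\Delta)$ be a $\Qq$-factorial dlt modification \cite[Proposition 3.3.1]{HMX14}. Then $Y$ is klt. Each $g$-exceptional divisor is an lc place of $(X,\Delta)$, so it does not appear in $g^*B$. Put $\Theta=\Delta_Y+g^*B$. The pair $(Y,\Theta)$ is crepant over $(X,\Delta+B)$, and its coefficients lie in the DCC set
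\[
I'=\big(I\cup(I+I)\cup\{1\}\big)\cap(0,1].
\]
Choose an lc place $E_0$ with center $V$ on $X$, and let $V'$ be its center on $Y$. For every $E$ we have $a(E;X,\Delta)=a(E;Y,\Delta_Y)\le a(E;Y)$. So it suffices to find an lc place $E$ of $(Y,\Theta)$ with center $V'$ and with $a(E;Y)$ bounded.

\medskip

\noindent Step 2. We fix the constants. Let $\gamma$ be given by Lemma \ref{le: gap} for $d$ and $I'$, and let $\tau=\tau(d,\gamma)$ be given by Theorem \ref{thm: pointwise}. The set
\[
I''=\{i+j\tau\mid i,j\in\Zz_{\ge0}\}\cap(0,1]
\]
is finite. By Theorem \ref{thm: ACC} there is $s\in(0,1)$ with the following property:
\begin{enumerate}
\item[$(*)$] in dimension $d$, the threshold of a divisor with coefficients in $I'$ with respect to an lc pair with coefficients in $I''$ never lies in $[1-s,1)$.
\end{enumerate}
We show that $\ell=\gamma/s$ works.

\medskip

\noindent Step 3. Let $\pi\colon W\to Y$ be a log resolution of $(Y,\Theta)$ and of the ideal of $V'$, on which $E_0$ is a divisor. Let $G_1,\dots,G_p$ be the components of $\pi^{-1}(V')$ that dominate $V'$. Put $k=\dim V'$. Take general hyperplane sections $H_1,\dots,H_k$ of $Y$, put $H=\sum H_i$, and choose a point $y$ of the finite set $V'\cap H_1\cap\dots\cap H_k$. If $k=0$, then $H=0$ and $y=V'$.

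By Bertini's theorem, $\pi$ is a log resolution of $(Y,\Theta+H)$ and this pair is lc. Some component of $E_0\cap\pi^*H_1\cap\dots\cap\pi^*H_k$ maps to $y$. Hence
\begin{equation}\label{eq: center}
y\text{ is an lc center of }(Y,\Theta+H).
\end{equation}
The other components of $\pi^{-1}(V')$ have images of dimension less than $k$, and these images miss $H_1\cap\dots\cap H_k$. So $\pi^{-1}(y)\subset\bigcup G_j$. Since $\ord_{G_j}H=0$, Lemma \ref{le: snc} gives
\begin{equation}\label{eq: mld}
\mld_y\big(Y,(1-s)\Theta+H\big)\ge\min_j\,a\big(G_j;Y,(1-s)\Theta\big).
\end{equation}

\medskip

\noindent Step 4. Suppose that the right side of \eqref{eq: mld} is at least $\gamma$. Apply Theorem \ref{thm: pointwise} to the identity of $Y$. We get an effective Cartier divisor $D$ through $y$ such that $(Y,(1-s)\Theta+H+\tau D)$ is lc near $y$. On this neighborhood $\lct(\Theta;Y,H+\tau D)\ge1-s$ and $H+\tau D\in I''$. By $(*)$, the pair $(Y,\Theta+H+\tau D)$ is lc near $y$. This contradicts \eqref{eq: center}.

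Therefore some $E=G_j$ satisfies
\begin{equation}\label{eq: small}
a(E;Y,\Theta)+s\ord_E\Theta=a\big(E;Y,(1-s)\Theta\big)<\gamma.
\end{equation}
The center of $E$ is $V'$, which contains $y$, and $a(E;Y,\Theta+H)=a(E;Y,\Theta)<\gamma$. By \eqref{eq: center} and Lemma \ref{le: gap}, $a(E;Y,\Theta)=0$. Then \eqref{eq: small} gives $a(E;Y)=\ord_E\Theta<\gamma/s$.
\end{proof}

\begin{remark}
Theorem \ref{thm: Cartier} could not replace Theorem \ref{thm: pointwise} in Step 4. If $\Theta$ has a component with coefficient $1$, then that component has log discrepancy $s$ for $(Y,(1-s)\Theta)$, and $s$ is chosen after $\tau$.
\end{remark}

\section{Applications of the boundedness of lc places}\label{sec: applications}

Theorem \ref{thm: dFEM} says that a threshold computed at a point is determined by a finite jet of the ideal. The order of this jet can now be chosen uniformly.

\begin{corollary}\label{cor: determinacy}
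For $d\in\Nn$ and $c>0$ there is $N\in\Nn$ with the following property. Let $\fa$ be an ideal on an lc variety $X$ of dimension $d$ with $\lct(\fa;X)=c$. Assume that this threshold is computed by a divisor over a closed point $x$. Then every ideal $\fb$ with $\fb+\fm_x^N=\fa+\fm_x^N$ has log canonical threshold $c$ near $x$.
\end{corollary}

\begin{proof}
By Lemma \ref{le: general} and Theorem \ref{thm: main}, there is a divisor $E$ over $x$ with $c\ord_E\fa=a(E;X)\le\ell$, where $\ell$ depends only on $d$ and $c$. Take $N>\ell/c$. Then $\ord_E\fm_x^N>\ord_E\fa$, and Theorem \ref{thm: dFEM} applies.
\end{proof}

We also need an upper bound for minimal log discrepancies. This is not new: Landi \cite{Lan26} deduces it from lower semicontinuity. Since it follows quickly from Theorem \ref{thm: main}, we include the argument.

\begin{lemma}\label{le: upper}
There is $M=M(d)$ such that $\mld_x(X)\le M$ for every closed point $x$ of a klt variety $X$ of dimension $d$.
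\end{lemma}

\begin{proof}
We may assume that $d\ge2$. By \cite[Lemma 1]{Xu14} there is a birational contraction $Y\to X$ whose exceptional locus is a prime divisor $S$ over $x$, such that $(Y,S)$ is plt and $-S$ is ample over $X$. Then $Y\to X$ is of Fano type and $-(K_Y+S)$ is ample over $X$. Push the complement of Theorem \ref{thm: complements} down to $X$. We get an lc pair $(X,B)$ near $x$ with $x$ as an lc center and with $nB$ integral, where $n=n(d)$. Now apply Theorem \ref{thm: main} with $\Delta=0$.
\end{proof}

If $X$ is klt, $(X,\prod\fa_j^{b_j})$ is lc at $x$ and all $\fa_j\subset\fm_x$, then the lemma gives $\sum b_j\le M$. So, by Lemma \ref{le: general}, Theorems \ref{thm: ACC}, \ref{thm: main} and \ref{thm: pointwise} also hold for $\Rr$-ideals on klt germs. We use them in this form below.

For a fixed germ and a finite set of exponents, the next statement is due to Musta\c t\u a and Nakamura \cite{MN18}.

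\begin{theorem}\label{thm: order}
For $d,r\in\Nn$ and a DCC set $I\subset\Rr_{>0}$ there is $\ell$ with the following property. Let $X$ be klt of dimension $d$ with $rK_X$ Cartier. Let $\fa$ be an $\Rr$-ideal with exponents in $I$ such that $(X,\fa)$ is lc at a closed point $x$. Then some divisor $E$ computing $\mld_x(X,\fa)$ satisfies $\ord_E\fm_x\le\ell$. If $\mld_x(X,\fa)>0$, then every such divisor does.
\end{theorem}

\begin{proof}
It is enough to show that every sequence $(X_i,x_i,\fa_i=\prod_j\fa_{ij}^{b_{ij}})$ of such data has a subsequence for which one $\ell$ works. Discard the factors that are trivial at $x_i$, and put $\beta=\min I$. At most $M/\beta$ factors remain. Passing to a subsequence, we may assume that their number is constant, and that each $b_{ij}$ is nondecreasing in $i$ with limit $b_j$. Put
\[
\fc_i=\prod_j\fa_{ij}^{b_j}.
\]
Raise the exponents to their limits one at a time. Theorem \ref{thm: ACC} shows that each step preserves log canonicity at $x_i$ for large $i$. So we may assume that $(X_i,\fc_i)$ is lc. By Theorem \ref{thm: discrete} there is $\gamma>0$, independent of $i$, such that $\mld_{x_i}(X_i,\fc_i)$ is either $0$ or at least $\gamma$.

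In the second case $\gamma\le\mld_{x_i}(X_i,\fa_i)\le M$. By Theorem \ref{thm: pointwise}, every computing divisor has order at most $M/\tau(d,\gamma)$ along $\fm_{x_i}$.

In the first case, Theorem \ref{thm: main} gives an lc place $F_i$ of $(X_i,\fc_i)$ over $x_i$ with $a(F_i;X_i)\le\ell_0$, where $\ell_0$ is independent of $i$. Then
\[
\ord_{F_i}\fm_{x_i}\le\sum_j\ord_{F_i}\fa_{ij}\le\ell_0/\beta.
\]
Put $s_i=\max_j(b_j-b_{ij})$. If $s_i=0$, then $\mld_{x_i}(X_i,\fa_i)=0$ and $F_i$ is the required divisor. If $s_i>0$, then every $E$ computing $\mld_{x_i}(X_i,\fa_i)$ satisfies
\[
s_i\ord_E\fm_{x_i}\le a(E;X_i,\fa_i)\le a(F_i;X_i,\fa_i)\le s_i\ell_0/\beta.
\]
Dividing by $s_i$ finishes the proof.
\end{proof}

For a finite set of exponents, the ACC for minimal log discrepancies on germs of bounded index is proved in \cite{Nak16}. With a DCC set we obtain the following partial result.

\begin{theorem}\label{thm: small}
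For $d,r\in\Nn$ and a DCC set $I\subset\Rr_{>0}$ there are $\delta,\ell>0$ with the following property. Consider klt germs $X\ni x$ of dimension $d$ with $rK_X$ Cartier, ideals $\fa\subset\Oo_X$ and numbers $b\in I$ such that $(X,\fa^b)$ is lc and $\mld_x(X,\fa^b)<\delta$. Then
\begin{enumerate}
\item $\mld_x(X,\fa^b)$ is computed by a divisor $E$ with $a(E;X)\le\ell$, and
\item these minimal log discrepancies form an ACC set.
\end{enumerate}
\end{theorem}

\begin{proof}
We require $\delta\le1/r$, which forces $\fa\subset\fm_x$. Let $T\subset(0,M]$ be the ACC set of local thresholds of such ideals.

We first find a finite set $I_0\subset\Rr_{>0}$ that meets $[b,c]$ whenever $b\in I$, $c\in T$ and $b\le c$. Each $p\in[0,M]$ lies in a bounded open interval $U_p$ that contains no element of $I$ above $p$ and no element of $T$ below $p$. Cover $[0,M]$ by finitely many $U_p$. Let $I_0$ consist of the positive numbers among these $p$ and the endpoints of these intervals. Suppose that $b\in U_p$. If $c\in U_p$, then $p\in[b,c]$. Otherwise the right endpoint of $U_p$ lies in $[b,c]$.

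By Theorem \ref{thm: discrete}, we can choose $\delta$ below all positive log discrepancies of lc pairs with exponent in $I_0$. Given $(X,\fa^b)$ as in the statement, pick $\bar b\in I_0$ such that $b\le\bar b$ and $(X,\fa^{\bar b})$ is lc near $x$. Any divisor computing $\mld_x(X,\fa^b)$ has log discrepancy less than $\delta$ for $(X,\fa^{\bar b})$, so it is an lc place of that pair. For every lc place $E$ of $(X,\fa^{\bar b})$ we have
\[
a(E;X)=\bar b\ord_E\fa,\qquad a(E;X,\fa^b)=(\bar b-b)\ord_E\fa.
\]
Hence an lc place $E$ over $x$ with the least value of $\ord_E\fa$ computes $\mld_x(X,\fa^b)$. By Theorem \ref{thm: main}, it satisfies $a(E;X)\le\ell$ for some $\ell$ depending only on $d$ and $I_0$. This proves (1). It also shows that $\mld_x(X,\fa^b)=k(\bar b-b)$, where $k$ and $\bar b$ range over finite sets and $b\in I$. This proves (2).
\end{proof}

\begin{remark}
The argument for Theorem \ref{thm: small} does not extend directly to several ideals whose exponents converge at different rates. One would need a bounded lc place with a prescribed order along one of the ideals, and Theorem \ref{thm: main} does not provide this.
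\end{remark}

\end{document}
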